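\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{claim*}{Claim}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\title{Cuts and sparse halves in $K_{r+1}$-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many edges must be deleted to make a $K_{r+1}$-free graph bipartite, and how sparse a half of its vertex set can one always find? For triangle-free graphs these are well-known problems of Erd\H os. For $r\ge3$, the Tur\'an graph was conjectured to be extremal for the first problem by Sudakov and for the second by Chung and Graham. We prove both conjectures for all sufficiently large $r$, with no restriction on the number of vertices. In fact, there is a constant $\gamma>0$ such that, for large $r$, the Tur\'an graph is extremal for sets of size $\alpha n$ whenever $\alpha\ge1/2-\gamma$. The main tool is a stability version of Tur\'an's theorem which improves F\"uredi's bound by a constant factor, uniformly in $r$ and in the number of edges.
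\end{abstract}

\section{Introduction}

A \emph{cut} of a graph splits its vertices into two classes, and the \emph{max-cut} is the largest number of edges that can run between the classes. A random cut captures half of the $m$ edges on average, and Edwards~\cite{Edw} showed that one can always gain a further $\Omega(\sqrt m)$. Much larger gains are available when there is more structure. Conlon, Fox, Kwan and Sudakov~\cite{CFKS} discovered that this happens for most hypergraph cut problems (see also~\cite{JP}). It also happens for graphs with a forbidden subgraph (see~\cite{Alon} and, for recent developments,~\cite{JTY}).

When a subgraph is forbidden, an equally old problem asks how many edges the best cut must \emph{miss}, in terms of the number of vertices. Write $D_k(G)$ for the least number of edges whose deletion makes $G$ $k$-partite, so that the max-cut of $G$ is $e(G)-D_2(G)$. Erd\H os~\cite{Erd} conjectured that every $n$-vertex triangle-free graph has $D_2(G)\le n^2/25$, and that it has $\lfloor n/2\rfloor$ vertices spanning at most $n^2/50$ edges. Both bounds would be attained by blow-ups of the pentagon. See~\cite{BCL,Raz} for partial results. This paper is about the corresponding problems for larger cliques.

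\subsection{Cuts and sparse sets in $K_{r+1}$-free graphs}

For $r\ge3$, the natural candidate for the extremal $K_{r+1}$-free graph is the Tur\'an graph $T_r(n)$, the complete $r$-partite graph with parts as equal as possible. Sudakov~\cite{Sud} proved that $T_3(n)$ is the $K_4$-free graph furthest from being bipartite, and conjectured the analogous statement for every $r\ge3$. Hu, Lidick\'y, Martins, Norin and Volec~\cite{HLMNV} verified the case $r=5$ using flag algebras. We are not aware of any other case being known. Our first theorem settles all but finitely many cases.

\begin{theorem}\label{thm:cut}
There is $r_0$ such that, for all $r\ge r_0$ and all $n$, every $n$-vertex $K_{r+1}$-free graph $G$ satisfies
\[
D_2(G)\le\frac{r-2}{4r}\,n^2\quad\text{if $r$ is even},\qquad
D_2(G)\le\frac{(r-1)^2}{4r^2}\,n^2\quad\text{if $r$ is odd}.
\]
Equality holds if and only if $r$ divides $n$ and $G=T_r(n)$.
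\end{theorem}

The second problem is part of the \emph{local density} problem of Erd\H os, Faudree, Rousseau and Schelp~\cite{EFRS}: how few edges can one guarantee on some set of $\alpha n$ vertices? Keevash and Sudakov~\cite{KS} showed that the Tur\'an graph is extremal when $\alpha$ is close enough to $1$ in terms of $r$. Chung and Graham~\cite{CG} conjectured that it is extremal for $\alpha=1/2$ and every $r\ge3$. Reiher~\cite{Rei} proved this for $r=3$, after Liu and Ma~\cite{LM} had treated regular graphs. For large $r$, we solve the local density problem on an interval that contains all of $[1/2,1]$. Let
\[
f(a)=\lfloor a\rfloor+(a-\lfloor a\rfloor)^2 .
\]

\begin{theorem}\label{thm:local}
There are $r_0$ and $\gamma>0$ such that, for all $r\ge r_0$, all $n$ and all $\alpha\in[1/2-\gamma,1]$, every $n$-vertex $K_{r+1}$-free graph has $\lfloor\alpha n\rfloor$ vertices spanning at most
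\[
\left(\alpha^2-\frac{f(\alpha r)}{r^2}\right)\frac{n^2}2
\]
edges. In particular, some $\lfloor n/2\rfloor$ vertices span at most $\frac{r-2}{8r}n^2$ edges if $r$ is even, and at most $\frac{(r-1)^2}{8r^2}n^2$ edges if $r$ is odd.
\end{theorem}

The Tur\'an graph attains this bound, subject to divisibility. We will also see that the statement is false if $1/2-\gamma$ is replaced by a sufficiently small positive constant.

Both theorems rest on a new stability result. For an $n$-vertex $K_{r+1}$-free graph $G$, let
\[
t(G)=\left(1-\frac1r\right)\frac{n^2}2-e(G),
\]
which is nonnegative by Tur\'an's theorem. F\"uredi~\cite{Fur} proved that $D_r(G)\le t(G)$. Much sharper bounds are known when $t(G)/n^2$ is very small in terms of $r$~\cite{BCLLP,KRS}, but our problems involve all values of $t(G)$ up to order $n^2/r$. We show that F\"uredi's bound can always be improved by a constant factor.

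\begin{theorem}\label{thm:stab}
There is an absolute constant $c>0$ such that, for every $r\ge2$, every $K_{r+1}$-free graph $G$ satisfies $D_r(G)\le(1-c)\,t(G)$.
\end{theorem}

The following deduction explains why it matters that $c$ does not depend on $r$. It fails for every $r$ if one uses F\"uredi's bound in place of Theorem~\ref{thm:stab}.

\begin{proof}[Proof of Theorem~\ref{thm:cut} given Theorem~\ref{thm:stab}]
Take an optimal partition of $G$ into $r$ parts, and divide the parts at random into groups of $\lfloor r/2\rfloor$ and $\lceil r/2\rceil$. Two given parts land in the same group with probability $\rho$, where $\rho=\frac{r-2}{2(r-1)}$ for even $r$ and $\rho=\frac{r-1}{2r}$ for odd $r$. Since $1/2-1/r\le\rho\le1/2$,
\[
D_2(G)\le\rho\, e(G)+(1-\rho)(1-c)\,t(G)\le\rho\left(1-\frac1r\right)\frac{n^2}2-\left(\frac c2-\frac2r\right)t(G).
\]
The first term on the right is the claimed bound. For $r>4/c$ the bound follows, and equality forces $t(G)=0$, that is, $r\mid n$ and $G=T_r(n)$. The converse is checked in Section~\ref{sec:constructions}.
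\end{proof}

To prove Theorem~\ref{thm:stab}, we run a random version of the greedy procedure behind F\"uredi's proof. It beats F\"uredi's bound by an amount proportional to the variance of the part sizes. We then show that, if this variance is small, the graph is so well structured that an entirely different partition does much better.

\subsection{Structure of the paper}

Section~\ref{sec:constructions} gives examples showing the limits of our theorems, and Section~\ref{sec:indep} contains two lemmas about independent sets. Theorem~\ref{thm:stab} is proved in Section~\ref{sec:stab}. Theorem~\ref{thm:local} takes more work, because a union of parts rarely has the right size. In Section~\ref{sec:reductions} we reduce it to the case $t(G)=O(n^2/r^2)$, which is treated in Section~\ref{sec:near}.

\subsection{Notation}

Throughout, $G$ is a $K_{r+1}$-free graph on a set $V$ of $n$ vertices. It is more convenient to work in the complement $H$ of $G$, which has independence number at most $r$. \emph{From now on, the words neighbour, adjacent, clique and independent refer to $H$.} We write $N(x)$ for the closed neighbourhood of $x$ in $H$, so $x\in N(x)$, and $N(P)=\bigcup_{x\in P}N(x)$.

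Give each vertex weight $w=r/n$. Let $\mu(S)=w|S|$ and $d(x)=\mu(N(x))$, and define
\[
h(S,T)=w^2\,|\{(x,y)\in S\times T:y\in N(x)\}|,\qquad h(S)=h(S,S),\qquad g(S)=\mu(S)^2-h(S).
\]
Thus $\mu(V)=r$ and $g(S)=2w^2e(G[S])$. Set
\[
\tau=h(V)-r=2w^2\,t(G).
\]
For a partition $V=V_1\cup\dots\cup V_r$, possibly with empty parts, let
\[
J=\sum_i g(V_i),\qquad X=\sum_i h(V_i,V\setminus V_i),\qquad Q=\sum_i(\mu(V_i)-1)^2 .
\]
Since $\sum_i\mu(V_i)^2=r+Q$, we have
\begin{equation}\label{eq:basic}
\tau=Q+X-J .
\end{equation}
Theorem~\ref{thm:stab} says that some partition has $J\le(1-c)\tau$.

We write $x^+=\max\{x,0\}$ and $x^-=\max\{-x,0\}$. All constants implied by $O(\cdot)$ and $\Omega(\cdot)$ are absolute. In particular, they never depend on $r$.

\section{Constructions}\label{sec:constructions}

Suppose that $r\mid n$. The number of edges missed by a cut of $T_r(n)$ is a multilinear function of the proportions in which the parts are split. Hence some optimal cut splits no part, and so $T_r(n)$ attains the bound in Theorem~\ref{thm:cut}. Similarly, if $S$ contains a proportion $y_i$ of the $i$th part, then $h(S)=\sum_iy_i^2\le f(\sum_iy_i)$ by convexity. So $T_r(n)$ attains the bound in Theorem~\ref{thm:local} when $\alpha n$ is an integer.

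Next, let $G$ be the join of a blown-up pentagon with classes of size $2q$ and a complete $(r-2)$-partite graph with classes of size $5q$. Then $t(G)=5q^2$. Again some optimal partition splits no class, which gives $D_r(G)=4q^2$. So Theorem~\ref{thm:stab} cannot hold with $c>1/5$ for any $r$.

Finally, we show that Theorem~\ref{thm:local} needs a lower bound on $\alpha$.

\begin{proposition}\label{prop:small}
There is $\alpha>0$ for which the conclusion of Theorem~\ref{thm:local} fails for all large $r$.
\end{proposition}

\begin{proof}
Fix a large even integer $\Delta$ and let $n=\lfloor r\Delta/(2\log \Delta)\rfloor$. For large $r$, there is a $\Delta$-regular graph $H$ on $n$ vertices with independence number at most $2n\log \Delta/\Delta\le r$ and second eigenvalue at most $2\sqrt \Delta$, since a random regular graph has both properties~\cite{Bol,Fri}. Let $\alpha=1/(10\log \Delta)$. As $w\le3\log \Delta/\Delta$, the expander mixing lemma shows that each set $S$ of $\lfloor\alpha n\rfloor$ vertices has
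\[
h(S)\le w\,(\alpha \Delta+2\sqrt \Delta+1)\,\mu(S)\le\alpha r/2 .
\]
Therefore $g(S)\ge(\alpha r-w)^2-\alpha r/2>(\alpha r)^2-f(\alpha r)$, using $f(a)\ge a-1/4$.
\end{proof}

\section{Basic facts about independent sets}\label{sec:indep}

We use the following theorem of Haxell~\cite{Hax}. If the vertices of a graph with maximum degree $\Delta$ are partitioned into nonempty classes of size at least $2\Delta$, then some independent set contains one vertex from each class.

\begin{lemma}\label{lem:trans}
Let $b>0$ and let $A_1,\dots,A_s\subseteq V$ be disjoint sets with $\mu(A_i)\ge b$ and $h(A_i,\bigcup_{j\ne i}A_j)\le b^2/8$ for all $i$. Then some independent set contains one vertex from each $A_i$.
\end{lemma}

\begin{proof}
From each $A_i$, discard the vertices whose neighbours in the other sets have total weight more than $b/4$. This discards weight at most $b/2$, so at least $b/(2w)$ vertices remain. The edges between the remaining sets form a graph of maximum degree at most $b/(4w)$, and Haxell's theorem applies.
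\end{proof}

The next lemma is a thinned version of the random construction used to prove the Caro--Wei bound (see~\cite{AS}). The thinning gives control over pairs of vertices.

\begin{lemma}\label{lem:cw}
For every $R\subseteq V$, there is a random independent set $P\subseteq R$ such that $\E|P|\ge2\mu(R)-h(R)$ and $\Pr(x,y\in P)\le8w^2$ for all distinct $x,y$. In particular, $H[R]$ has independence number at least $2\mu(R)-h(R)$.
\end{lemma}

\begin{proof}
Let $d_x=\mu(N(x)\cap R)$. Order $R$ uniformly at random and call $x$ \emph{early} if it is the first vertex of $N(x)\cap R$. This has probability $w/d_x$. Put each early vertex $x$ in $P$ independently with probability $d_x(2-d_x)^+\le1$. Then $P$ is independent, and $\E|P|\ge w\sum_{x\in R}(2-d_x)=2\mu(R)-h(R)$.

Let $x,y$ be distinct and nonadjacent. If both are early and $x$ precedes $y$, then $x$ is first in $(N(x)\cup N(y))\cap R$ and $y$ is first in $N(y)\cap R$. These two events are independent, because $x\notin N(y)$. Hence both vertices are early with probability at most $2w^2/(d_xd_y)$, and both lie in $P$ with probability at most $8w^2$.
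\end{proof}

\section{Proof of Theorem~\ref{thm:stab}}\label{sec:stab}

Give the vertices independent exponential \emph{clocks} $\xi_x$ of rate $w$. Start with $U_0=V$. While $U_{i-1}$ is nonempty, let the \emph{pivot} $v_i$ be its vertex with the smallest clock, and set $V_i=N(v_i)\cap U_{i-1}$ and $U_i=U_{i-1}\setminus V_i$. The pivots form an independent set, so there are at most $r$ of them. Adding empty parts, we obtain a random partition of $V$ into $r$ parts. In this section $J$, $X$ and $Q$ refer to this partition.

This procedure is the pivot algorithm of Ailon, Charikar and Newman~\cite{ACN}. Norin and Sun~\cite{NS} used a related procedure to find large cuts. As in~\cite{ACN}, we begin by counting induced paths.

\begin{lemma}\label{lem:identity}
We have $\E J=\tau-\E Q$.
\end{lemma}

\begin{proof}
Given the earlier pivots, $v_i$ is uniformly distributed on $U=U_{i-1}$. The sums
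\[
\sum_{v\in U}g(N(v)\cap U)\qquad\text{and}\qquad\sum_{v\in U}h(N(v)\cap U,\,U\setminus N(v))
\]
both equal $w^2$ times the number of ordered induced three-vertex paths in $H[U]$. Hence $\E g(V_i)=\E h(V_i,U_i)$. As $X=2\sum_ih(V_i,U_i)$, we get $\E X=2\E J$. Now apply~\eqref{eq:basic}.
\end{proof}

Let $J^*=2w^2D_r(G)$ be the smallest value of $J$ over all partitions into $r$ parts. The main step is the following complementary bound.

\begin{lemma}\label{lem:variance}
There is an absolute constant $C\ge2$ such that, if $w\le1$ and $d(x)\le3$ for all $x$, then $J^*\le C\,\E Q$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:stab} given Lemma~\ref{lem:variance}]
Let $c=1/(C+1)\le1/3$. We use induction on $n$. If $n\le r$ then $D_r(G)=0$, so assume $n>r$. Suppose first that some vertex $x$ has $d(x)>3$. Then its degree in $G$ is less than $n-3n/r$, so
\[
t(G)-t(G-x)>\left(1-\frac1r\right)\left(n-\frac12\right)-n+\frac{3n}r\ge\frac{3n}{2r}.
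\]
Adding $x$ to the smallest part of an optimal partition of $G-x$ shows that $D_r(G)\le D_r(G-x)+n/r$, and we are done by induction. If there is no such vertex, Lemmas~\ref{lem:identity} and~\ref{lem:variance} give $J^*\le\tau-\E Q\le\tau-J^*/C$. That is, $J^*\le(1-c)\tau$.
\end{proof}

For the rest of the section, assume that $w\le1$ and $d(x)\le3$ for all $x$. Let $\kappa=10^{-4}$ and
\[
\partial(x)=h(N(x),V\setminus N(x))=w\sum_{y\in N(x)}\mu(N(y)\setminus N(x)).
\]
Call $x$ \emph{typical} if $|d(x)-1|\le\kappa$ and $\partial(x)\le\kappa$. Also let
\[
M(x)=\{y\notin N(x):\mu(N(x)\setminus N(y))\le1/2\}.
\]
Define $Q_x=(\mu(V_i)-1)^2$ if $x$ is the pivot $v_i$, and $Q_x=0$ if $x$ is not a pivot. Then $Q\ge\sum_xQ_x$.

\begin{lemma}\label{lem:local}
If $x$ is not typical, then $\E Q_x=\Omega(w)$. If $x$ is typical, then $\E Q_x=\Omega(w\,\mu(M(x)))$.
\end{lemma}

\begin{proof}
For $0<s\le1$, let $\mathcal E_s$ be the event that $s/2\le\xi_x\le s$ and that all other clocks in $N(x)$ exceed $s$. Then
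\[
\Pr(\mathcal E_s)\ge(e^{-ws/2}-e^{-ws})\,e^{-3s}=\Omega(ws).
\]
On $\mathcal E_s$ the vertex $x$ is a pivot, and all earlier pivots lie outside $N(x)$. The clocks outside $N(x)$ are independent of $\mathcal E_s$.

\begin{claim*}
Let $Y\subseteq V\setminus N(x)$ satisfy $\mu(Y)\le3$. Given $\mathcal E_1$, the probability that $Y$ contains a pivot earlier than $x$ is at least $\mu(Y)/100$.
\end{claim*}

\begin{proof}
For $z\in Y$, let $\mathcal F_z$ be the event that $\xi_z<1/2$ and that all other clocks in $(Y\cup N(z))\setminus N(x)$ exceed $1/2$. These events are disjoint and independent of $\mathcal E_1$. Each has probability at least $(1-e^{-w/2})e^{-3}\ge w/100$. On $\mathcal E_1\cap\mathcal F_z$, the vertex $z$ precedes $x$ and all of its own neighbours, so it is a pivot earlier than $x$.
\end{proof}

Suppose that $x$ is typical. Each $y\in M(x)$ has $\mu(N(y)\cap N(x))\ge0.49$, so $\mu(M(x))\le\partial(x)/0.49\le3$. If a vertex of $M(x)$ is a pivot earlier than the pivot $x$, then the part of $x$ has weight at most $1/2$, and $Q_x\ge1/4$. The second assertion now follows from the claim with $Y=M(x)$.

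For the first assertion, let $\Lambda(s)$ be the expected weight, given $\mathcal E_s$, of the vertices of $N(x)$ that are taken by pivots earlier than $x$. By Jensen's inequality,
\begin{equation}\label{eq:jensen}
\E Q_x\ge\Pr(\mathcal E_s)\,\bigl(d(x)-1-\Lambda(s)\bigr)^2 .
\end{equation}
On $\mathcal E_s$, a vertex $y\in N(x)$ is taken in this way precisely when $N(y)\setminus N(x)$ contains an earlier pivot. This requires a clock below $s$ in that set, so it has probability at most $3s$. Thus $\Lambda(s)\le9s$. On the other hand, the claim applied to the sets $N(y)\setminus N(x)$ gives $\Lambda(1)\ge\partial(x)/100$.

Suppose that $x$ is not typical. If $|d(x)-1|\ge\kappa/200$, take $s=\kappa/3600$. Otherwise $\partial(x)>\kappa$, and we take $s=1$. In both cases $|d(x)-1-\Lambda(s)|\ge\kappa/400$, so~\eqref{eq:jensen} gives $\E Q_x=\Omega(w)$.
\end{proof}

We now build a partition that pays only for the two kinds of defect detected by Lemma~\ref{lem:local}.

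\begin{proof}[Proof of Lemma~\ref{lem:variance}]
Let $B_0$ be the set of vertices that are not typical. Call $x$ \emph{good} if it is typical and $\mu(N(x)\cap B_0)\le\kappa$, and let $B$ be the set of vertices that are not good. As $h(B_0,V)\le3\mu(B_0)$, we have $\mu(B)\le(1+3/\kappa)\mu(B_0)$.

For a good vertex $x$, let $T(x)$ be the set of typical $y\in N(x)$ with $\mu(N(y)\setminus N(x))\le0.01$. By Markov's inequality, $\mu(N(x)\setminus T(x))\le101\kappa$, so $0.98\le\mu(T(x))\le1.01$. Each $y\in T(x)$ has $|d(x)-d(y)|\le2\kappa$, and hence
\begin{equation}\label{eq:close}
\mu(N(y)\,\triangle\,N(x))\le0.03\qquad\text{and}\qquad\mu(N(y)\setminus T(x))\le0.03 .
\end{equation}
Choose a maximal collection of good vertices $x_1,\dots,x_s$ for which the sets $T(x_i)$ are disjoint. By~\eqref{eq:close}, Lemma~\ref{lem:trans} applies to these sets with $b=0.98$. It gives an independent set of size $s$, so $s\le r$.

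For each good vertex $x$, pick an $i$ such that $T(x)$ meets $T(x_i)$, and put $x$ in part $i$. By~\eqref{eq:close}, $\mu(N(x)\triangle N(x_i))\le0.06$. So two good vertices $x,y$ in the same part have $\mu(N(x)\triangle N(y))\le0.12$, and if $y\notin N(x)$ then $y\in M(x)$. Put each vertex of $B$ in a uniformly random one of the $r$ parts, independently. In expectation, the pairs that meet $B$ contribute at most $2\mu(B)\mu(V)/r=2\mu(B)$. Therefore
\[
J^*\le2\mu(B)+\sum_{x\text{ typical}}w\,\mu(M(x))=O(\E Q),
\]
by Lemma~\ref{lem:local}.
\end{proof}

\section{Reductions for the proof of Theorem~\ref{thm:local}}\label{sec:reductions}

We first pass to fractional sets. For $\phi:V\to[0,1]$, let
\[
\mu(\phi)=w\sum_x\phi(x),\qquad h(\phi)=w^2\sum_x\sum_{y\in N(x)}\phi(x)\phi(y).
\]
Let $F(a)$ be the maximum of $h(\phi)$ over all $\phi$ with $\mu(\phi)\le a$.

\begin{proposition}\label{prop:frac}
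There are $a_0$ and $0<\gamma\le1/6$ such that $F(a)\ge f(a)$ whenever $a\ge a_0$ and $(1/2-\gamma)r\le a\le r$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:local} given Proposition~\ref{prop:frac}]
Let $r\ge3a_0$ and $a=\alpha r$. Take $\phi$ with $h(\phi)\ge f(a)$ and, increasing $\phi$ if necessary, $\mu(\phi)=a$. Then $\sum_x\phi(x)=\alpha n$ and
\[
\sum_{xy\in E(G)}\phi(x)\phi(y)=\frac{a^2-h(\phi)}{2w^2}\le\left(\alpha^2-\frac{f(\alpha r)}{r^2}\right)\frac{n^2}2 .
\]
When mass is moved from one vertex to another, the left-hand side is a concave function of the amount moved. So, without increasing it, we can arrange that $\phi$ has at most one non-integer value. The set $\phi^{-1}(1)$ is then as required.
\end{proof}

We prove Proposition~\ref{prop:frac} by induction on $r$, with $a$ fixed. The induction hypothesis will only be used in the following form.

\begin{itemize}
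\item[$(*)$] Let $\ell$ be an integer with $a\le\ell<r$. If some $S\subseteq V$ has $\mu(S)\ge\ell$ and $H[S]$ has independence number at most $\ell$, then $F(a)\ge f(a)$.
\end{itemize}
To see this, apply the hypothesis to $H[S]$ with $\ell$ in place of $r$. The vertex weight there is $w'=\ell/|S|\le w$, so we may multiply the resulting function by $w'/w$. For the smallest value of $r$, statement $(*)$ is vacuous, so no separate base case is needed.

\subsection{Reduction to large minimum degree}

\begin{lemma}\label{lem:mindeg}
If $d(x)\le1$ for some $x$, or if $\tau\ge2r$, then $F(a)\ge f(a)$.
\end{lemma}

\begin{proof}
If $\tau\ge2r$, the constant function $\phi=a/r$ has $h(\phi)\ge3a^2/r\ge a\ge f(a)$.

Now let $x$ minimise $d(x)$ and suppose that $b=d(x)\le1$. The set $S=V\setminus N(x)$ has weight $r-b$, and $H[S]$ has independence number at most $r-1$. If $a\le r-1$, we are done by $(*)$. Otherwise $a=r-\sigma$ with $0\le\sigma<1$, and $f(a)=r-1+(1-\sigma)^2$. By Tur\'an's theorem,
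\[
h(S)\ge\frac{\mu(S)^2}{r-1}\ge r-1+2(1-b).
\]
If $b\le\sigma$, the function equal to $a/\mu(S)$ on $S$ and zero elsewhere gives $F(a)\ge a^2/(r-1)\ge f(a)$. If $b>\sigma$, let $\phi$ be $1$ on $S$ and $(b-\sigma)/b$ on $N(x)$. Then $\mu(\phi)=a$. Since $h(N(x),V)\ge b^2$,
\[
h(\phi)\ge h(S)+(b-\sigma)^2\ge r-1+2(1-b)+(b-\sigma)^2\ge f(a).\qedhere
\]
\end{proof}

From now on we assume that $d(x)>1$ for all $x$ and that $\tau\le2r$. Note that $\tau=w\sum_x(d(x)-1)>0$ and $\tau/a\le6$. For $S\subseteq V$, define
\[
\theta(S)=|\mu(S)-1|+g(S)+h(S,V\setminus S),
\]
which measures how far $S$ is from being an isolated clique of weight $1$. Using Theorem~\ref{thm:stab}, fix a partition $V_1,\dots,V_r$ with $J\le(1-c)\tau$. By~\eqref{eq:basic}, $Q+X=\tau+J\le2\tau$. The degree assumption gives $\mu(V_i)\le h(V_i,V)\le\mu(V_i)^2+h(V_i,V\setminus V_i)$, that is,
\[
1-\mu(V_i)\le(\mu(V_i)-1)^2+h(V_i,V\setminus V_i).
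\]
The numbers $1-\mu(V_i)$ sum to zero, so $\sum_i|\mu(V_i)-1|\le2(Q+X)\le4\tau$. Hence
\begin{equation}\label{eq:theta}
\sum_i\theta(V_i)\le7\tau .
\end{equation}

\subsection{Reduction to the almost-extremal case}

Let $k=\lceil a\rceil$. We will construct fractional sets of weight close to $k$. The next lemma bounds the cost of correcting their weight.

\begin{lemma}\label{lem:adjust}
Suppose that $\phi:V\to[0,1]$ equals $1$ on a set $S$ with $\theta(S)\le42$. Then
\[
F(a)-f(a)\ge h(\phi)-k-2\left(1+\frac\tau a\right)(\mu(\phi)-k)^+-O(\theta(S)).
\]
\end{lemma}

\begin{proof}
Let $\sigma=k-a$, so that $f(a)=k-2\sigma+\sigma^2$. Obtain $\phi'$ from $\phi$ by lowering its value on $S$ to $1-\sigma$. Both $h(S)$ and $h(S,V)$ equal $1+O(\theta(S))$, so
\[
h(\phi')=h(\phi)-2\sigma+\sigma^2+O(\theta(S))=f(a)+h(\phi)-k+O(\theta(S)).
\]
Let $u=(\mu(\phi')-a)^+\le(\mu(\phi)-k)^++\theta(S)$. As $d(x)>1$ for all $x$,
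\[
h(\phi')\le w\sum_x\phi'(x)d(x)\le\mu(\phi')+\tau\le a+u+\tau .
\]
Multiplying $\phi'$ by $a/(a+u)$ makes its weight at most $a$. It lowers $h(\phi')$ by at most $2u\,h(\phi')/(a+u)\le2u(1+\tau/a)$.
\end{proof}

We also record two standard facts about a uniformly random subset $I$ of $\{1,\dots,\ell\}$ of size $p\ell$. Any two distinct indices both lie in $I$ with probability at least $p(p-1/\ell)$. Also, for real numbers $b_1,\dots,b_\ell$, the variance of $\sum_{i\in I}b_i$ is at most $\sum_ib_i^2$.

\begin{lemma}\label{lem:far}
There is an absolute constant $\tau_0$ such that, if $\gamma\le c/16$, $a_0$ is sufficiently large and $\tau\ge\tau_0$, then $F(a)\ge f(a)$.
\end{lemma}

\begin{proof}
Let $\phi$ be the indicator function of the union of $k$ randomly chosen parts $V_i$, and let $p=k/r\ge1/3$. We may assume that $p-1/r\ge1/2-2\gamma$. Using $Q+X=\tau+J$ and $J\le(1-c)\tau$,
\[
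\E h(\phi)\ge p(r+Q-J)+p(1/2-2\gamma)X\ge k+p\bigl((1/2-2\gamma)(\tau+J)-J\bigr)\ge k+\frac{c\tau}{12}.
\]
Also $\E|\mu(\phi)-k|\le\sqrt Q\le\sqrt{2\tau}$. By~\eqref{eq:theta}, one of the chosen parts always has $\theta(V_i)\le21\tau/r\le42$. Averaging Lemma~\ref{lem:adjust} gives
\[
F(a)-f(a)\ge c\tau/12-O(\sqrt\tau+\tau/r),
\]
which is positive when $\tau$ and $r$ are large.
\end{proof}

\section{Sparse sets in almost-extremal graphs}\label{sec:near}

It remains to prove Proposition~\ref{prop:frac} when $0<\tau\le\tau_0$. Here a random union of parts may fail, since a few parts of the wrong size can make the correction in Lemma~\ref{lem:adjust} too expensive. We will show that $H$ consists of many almost isolated cliques and a remainder of bounded weight. We then take the whole remainder and randomise only over the cliques.

Fix a sufficiently small absolute constant $\eps>0$, and let $\gamma=\min\{\eps,c/16\}$. Then take $\eta>0$ sufficiently small in terms of $\eps$ and $\tau_0$, and finally take $a_0$ sufficiently large. Implied constants do not depend on $\eps$, $\eta$ or $a_0$.

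\begin{lemma}\label{lem:cliques}
There are disjoint cliques $C_1,\dots,C_\ell$ with $0\le r-\ell=O(1/\eta)$, and a set $W$ with $\mu(W)\le\tau/20$, such that:
\begin{enumerate}
\item[(i)] $\theta(C_i)=O(\eta\tau)$ for each $i$, and $\sum_i\theta(C_i)=O(\tau)$;
\item[(ii)] every vertex $x\notin W$ with $\mu(N(x)\triangle C_i)\le1/200$ belongs to $C_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call an index $i$ \emph{light} if $\theta(V_i)\le\eta\tau$. By~\eqref{eq:theta}, all but at most $7/\eta$ indices are light. For light $i$, let
\[
V_i'=\{x\in V:\mu(N(x)\triangle V_i)\le1/100\}.
\]
These sets are disjoint. Since $w\sum_{x\in V_i}\mu(N(x)\triangle V_i)\le\theta(V_i)$, we have $\mu(V_i\setminus V_i')\le100\,\theta(V_i)$. Each vertex of $V_i'\setminus V_i$ has neighbours of total weight at least $1/2$ in $V_i$, so $\mu(V_i'\setminus V_i)\le2\theta(V_i)$. In particular, $\mu(V_i')\le1.01$ and $h(V_i')\ge0.9$.

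Choose a maximal set $D$ of light indices for which there are distinct $x_i,y_i\in V_i'$ $(i\in D)$ that together form an independent set of size $2|D|$. Let
\[
W=\bigcup_{i\in D}\bigl((N(x_i)\cup N(y_i))\setminus V_i'\bigr),\qquad S=V\setminus\Bigl(W\cup\bigcup_{i\in D}V_i'\Bigr).
\]
Then $\mu(W)\le|D|/40$, $\mu(S)\ge r-1.1|D|$ and $h(S)\le r+\tau-0.9|D|$. No vertex of $S$ is adjacent to any $x_i$ or $y_i$, so $H[S]$ has independence number at most $r-2|D|$. By Lemma~\ref{lem:cw},
\[
r-2|D|\ge2\mu(S)-h(S)\ge r-\tau-1.3|D| .
\]
Hence $|D|\le2\tau\le1/\eta$ and $\mu(W)\le\tau/20$.

For light $i\notin D$, the set $C_i=V_i'\setminus W$ is a clique by the maximality of $D$. Discard the at most $1/\eta$ indices with $\mu(V_i'\cap W)>\eta\tau$. For each remaining index, let
\[
\beta_i=\mu(C_i\triangle V_i)\le102\,\theta(V_i)+\mu(V_i'\cap W).
\]
Then $\beta_i=O(\eta\tau)$ and $\sum_i\beta_i=O(\tau)$. As $\mu(C_i)\le2$ and $d(x)\le2$ for $x\in C_i$, we have $\theta(C_i)\le\theta(V_i)+O(\beta_i)$. This gives (i). Since $\beta_i\le1/200$, a vertex as in (ii) lies in $V_i'\setminus W=C_i$. Relabelling the remaining indices completes the proof.
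\end{proof}

Write $\theta_i=\theta(C_i)$. Let $Z$ be the set of vertices $x\notin\bigcup_iC_i$ such that $\mu(C_i\setminus N(x))\le\eps$ for some $i$. Assign each of them to one such $i$, giving a partition $Z=Z_1\cup\dots\cup Z_\ell$. Define
\[
U_i=C_i\cup Z_i,\qquad R=V\setminus\bigcup_iU_i,\qquad s=r-\ell,\qquad\delta=\mu(R)-s,
\]
\[
\Gamma=h(R)-s-2\delta,\qquad A=h(R,V\setminus R),\qquad B=\sum_i\sum_{j\ne i}h(U_i,U_j).
\]
We have $\mu(Z_i)\le2\theta_i$. So $|\mu(U_i)-1|\le3\theta_i$ and $g(U_i)\le2\eps\mu(Z_i)+\mu(Z_i)^2=O(\eps\theta_i)$, which gives $h(U_i)=2\mu(U_i)-1+O(\eps\theta_i)$. As $\sum_i\mu(U_i)=\ell-\delta$, it follows that
\begin{equation}\label{eq:U}
\mu(Z)=O(\tau),\qquad|\delta|=O(\tau),\qquad\sum_ih(U_i)=\ell-2\delta+O(\eps\tau).
\end{equation}
Expanding $h(V)=r+\tau$ now gives
\begin{equation}\label{eq:tau}
\Gamma+2A+B=\tau+O(\eps\tau).
\end{equation}
Moreover, the degree assumption gives $h(R)+A\ge\mu(R)$, that is,
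\begin{equation}\label{eq:deg}
\Gamma+A\ge-\delta .
\end{equation}

If $H[R]$ had independence number at most $s$, Lemma~\ref{lem:cw} would give $\Gamma\ge0$. It may have larger independent sets, because an independent set in $R$ can dominate some of the cliques. However, a random independent set rarely does so.

\begin{lemma}\label{lem:gamma}
We have $\Gamma\ge-\eps\tau$.
\end{lemma}

\begin{proof}
Let $P\subseteq R$ be the random independent set from Lemma~\ref{lem:cw}, so that $\E|P|\ge2\mu(R)-h(R)=s-\Gamma$. Call $i$ \emph{blocked} if $\mu(C_i\setminus N(P))<\eps/2$. Lemma~\ref{lem:trans}, with $b=\eps/2$, applies to the sets $C_i\setminus N(P)$ for which $i$ is not blocked. The resulting independent set can be added to $P$. So at least $|P|+\ell-r=|P|-s$ indices are blocked.

Fix $i$, and for $x\in R$ let $u(x)=\mu(N(x)\cap C_i)$. Since $x\notin Z$, we have $u(x)<\mu(C_i)-\eps$. If $i$ is blocked, then $\sum_{x\in P}u(x)>\mu(C_i)-\eps/2\ge1/2$, and so
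\[
\sum_{x\in P}u(x)\sum_{y\in P\setminus\{x\}}u(y)\ge\frac\eps2\sum_{x\in P}u(x)\ge\frac\eps4 .
\]
The left-hand side has expectation at most $8h(R,C_i)^2\le8\theta_i^2$. Thus $i$ is blocked with probability at most $32\theta_i^2/\eps$, and
\[
-\Gamma\le\E|P|-s\le\frac{32}\eps\sum_i\theta_i^2=O(\eta\tau_0\tau/\eps).
\]
This is at most $\eps\tau$ by the choice of $\eta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:frac}]
By Lemmas~\ref{lem:mindeg} and~\ref{lem:far}, we may work in the setting of this section. By~\eqref{eq:tau} and Lemma~\ref{lem:gamma}, both $A$ and $B$ are $O(\tau)$.

Let $I$ be a uniformly random subset of $\{1,\dots,\ell\}$ of size $k-s$, and let $p=(k-s)/\ell$. As $a_0$ is large, $1/2-2\eps\le p\le1$. Let $\lambda\in[0,1]$ be any number with $\lambda\mu(Z)\le\delta^-$. Define $\phi$ to be $1$ on $R\cup\bigcup_{i\in I}U_i$, to be $\lambda$ on $\bigcup_{i\notin I}Z_i$, and to be zero elsewhere. Then
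\[
\E\mu(\phi)-k=(1-p)\bigl(\delta+\lambda\mu(Z)\bigr)\le(1-p)\,\delta^+ .
\]
Up to an additive constant, $\mu(\phi)$ equals $\sum_{i\in I}(\mu(U_i)-\lambda\mu(Z_i)-1)$. Its variance is therefore $O(\sum_i\theta_i^2)=O(\eta\tau^2)$, and so
\[
\E(\mu(\phi)-k)^+\le(1-p)\,\delta^++O(\eps\tau).
\]
Next, using~\eqref{eq:U},
\begin{align*}
\E h(\phi)&\ge h(R)+p\sum_ih(U_i)+2pA+p(p-1/\ell)B+2(1-p)\lambda\,h(Z,R)\\
&=k+2(1-p)\delta+\Gamma+2pA+p^2B+2(1-p)\lambda\,h(Z,R)+O(\eps\tau).
\end{align*}
Apply Lemma~\ref{lem:adjust} with $S=C_i$ for some $i\in I$, and take expectations. Since $\tau/a\le\eps$, we obtain
\begin{equation}\label{eq:main}
F(a)-f(a)\ge\Gamma+2pA+p^2B-2(1-p)\,\delta^-+2(1-p)\lambda\,h(Z,R)-O(\eps\tau).
\end{equation}

Suppose first that $\delta^-\le\tau/10$, and take $\lambda=0$. By Lemma~\ref{lem:gamma} and~\eqref{eq:tau},
\[
\Gamma+2pA+p^2B\ge\tfrac14(\Gamma+2A+B)-O(\eps\tau)\ge\tau/4-O(\eps\tau).
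\]
So the right-hand side of~\eqref{eq:main} is at least $\tau/4-\tau/10-O(\eps\tau)>0$.

We may now assume that $\delta^->\tau/10$. By~\eqref{eq:deg}, $\Gamma+2pA\ge\delta^-+(2p-1)A\ge\delta^--O(\eps\tau)$. Hence~\eqref{eq:main} gives
\begin{equation}\label{eq:main2}
F(a)-f(a)\ge(2p-1)\,\delta^-+p^2B+2(1-p)\lambda\,h(Z,R)-O(\eps\tau).
\end{equation}
If $p\ge2/3$, this is positive with $\lambda=0$. So assume $p<2/3$. Then $a\le k=s+p\ell\le\ell$. Also $\ell<r$, since $\delta<0$ forces $s>0$. There are two remaining cases.

If $\mu(Z)\le\delta^-$, then $S=\bigcup_iC_i$ has weight $\ell-\delta-\mu(Z)\ge\ell$. As $S$ is a union of $\ell$ cliques, we are done by $(*)$.

If $\mu(Z)>\delta^-$, take $\lambda=\delta^-/\mu(Z)$, which is $\Omega(1)$ by~\eqref{eq:U}. We have $\mu(Z\setminus W)\ge\tau/20$. By Lemma~\ref{lem:cliques}(ii), each $x\in Z_i\setminus W$ has $\mu(N(x)\triangle C_i)>1/200$, and therefore
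\[
\mu(N(x)\setminus U_i)\ge1/200-\eps-\mu(Z_i)\ge1/400 .
\]
Summing over these vertices gives $B+h(Z,R)\ge\tau/8000$. Since $(2p-1)\delta^-\ge-O(\eps\tau)$, the right-hand side of~\eqref{eq:main2} is $\Omega(\tau)-O(\eps\tau)$. This is positive, which completes the proof.
\end{proof}

\section{Concluding remarks}

We have proved the conjectures of Sudakov and of Chung and Graham for all $r\ge r_0$. The constant $r_0$ is effective but very large, and our argument does not reach the small cases or Erd\H os's problems for triangle-free graphs. One way to lower $r_0$ would be to find the best constant in Theorem~\ref{thm:stab}. We expect the pentagon construction from Section~\ref{sec:constructions} to be extremal.

\begin{conjecture}
Every $K_{r+1}$-free graph $G$ satisfies $D_r(G)\le\frac45\,t(G)$.
\end{conjecture}

By the random grouping argument in the introduction, this would give the bound in Theorem~\ref{thm:cut} for all $r\ge9$.

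It would also be interesting to find the infimum of those $\alpha_0$ for which the conclusion of Theorem~\ref{thm:local} holds for all $\alpha\in[\alpha_0,1]$ and all large $r$. Theorem~\ref{thm:local} and Proposition~\ref{prop:small} show that it lies strictly between $0$ and $1/2$.

Finally, by the graph removal lemma, the bounds in Theorems~\ref{thm:cut} and~\ref{thm:local} remain valid, up to an additive $o(n^2)$, when $K_{r+1}$ is replaced by any fixed graph of chromatic number $r+1$.

\end{document}
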